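\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{Supp}}

\begin{document}

\title{Dynamical degrees and topological conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The dynamical degrees $\lambda_1,\dots,\lambda_n$ of a dominant rational
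self-map of an $n$-fold are birational invariants \cite{DS05}. For an
endomorphism of a projective manifold they are spectral radii on cohomology,
so they are also invariant under topological conjugacy. This argument says
nothing about maps of $\C^n$, since a homeomorphism of $\C^n$ need not extend
to any algebraic compactification.

Two pieces of information are known to survive. The last degree $\lambda_n$
counts the preimages of a general point. The entropy is at most
$\log\max_k\lambda_k$ \cite{DS05}, with equality for polynomial automorphisms of
the plane \cite{FM89, Smi90}, for polynomial maps of the plane with
$\lambda_1>\lambda_2$ \cite{DDG10}, and when $\lambda_n$ exceeds all the other
degrees \cite{Gue05}. These results leave open whether $\lambda_1$ is a
topological invariant, already for polynomial maps of $\C^2$. If
$\lambda_1<\lambda_2$, then both of them only see $\lambda_2$.

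We prove that $\lambda_1$ is a topological invariant of every dominant rational
map of $\C^2$, and that the same holds for its local analog, the attraction
rate of a germ. In $\C^3$ the statement is false in general. We show that it
is true for maps that preserve no fibration, with the possible exception of
polynomial automorphisms. Our method does not cover dimensions $\geq 4$.

\section{Degrees and homeomorphisms}

\begin{defn}\label{basic.defn}
Let $f:\C^n\dashrightarrow\C^n$ be a dominant rational map. Its {\it degree}
$\deg f$ is the degree of the coprime forms that define it as a map of $\PP^n$,
and
$$
\lambda_1(f):=\lim_{m\to\infty}\bigl(\deg f^m\bigr)^{1/m}.
$$
The degree of a rational function is the larger of the degrees of its numerator
and denominator, written in lowest terms.

Two such maps $f,g$ are {\it topologically conjugate} if there is a
homeomorphism $h:\C^n\to\C^n$ such that $h\circ f=g\circ h$ wherever both sides
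are defined. Nothing is assumed about the regularity of $h$ or its growth at
infinity.

We call $f$ {\it primitive} if there is no field
$\C\subset L\subset\C(x_1,\dots,x_n)$ of transcendence degree strictly between
$0$ and $n$ such that $f^*L\subset L$.

For two families of positive numbers, $a_i\asymp b_i$ means that $a_i/b_i$ and
$b_i/a_i$ are bounded.
\end{defn}

\begin{thm}\label{plane.thm}
Let $f,g:\C^2\dashrightarrow\C^2$ be topologically conjugate, dominant rational
maps. Then $\lambda_1(f)=\lambda_1(g)$.
\end{thm}

\begin{thm}\label{space.thm}
Let $n\in\{2,3\}$ and let $f,g:\C^n\dashrightarrow\C^n$ be topologically
conjugate, dominant rational maps. Assume that $f$ is primitive and is not a
polynomial automorphism. Then
$$
\deg f^m\asymp\deg g^m.
$$
In particular, $\lambda_1(f)=\lambda_1(g)$.
\end{thm}

The inverse of a primitive birational map is primitive, as one sees by replacing
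$L$ with its algebraic closure in $\C(x_1,\dots,x_n)$. For a birational map of a
threefold, $\lambda_2(f)=\lambda_1(f^{-1})$ and $\lambda_3(f)=1$. This gives the
following.

\begin{cor}
Let $f$ be a primitive birational map of $\C^3$ that is not a polynomial
automorphism. Then every rational map that is topologically conjugate to $f$ has
the same dynamical degrees as $f$. \qed
\end{cor}

Next let $f:(\C^2,0)\to(\C^2,0)$ be a holomorphic germ that is dominant, that
is, whose Jacobian is not identically $0$. Let $c(f)$ be the lowest degree in
its Taylor expansion. The {\it attraction rate} of $f$, studied in \cite{FJ07},
is $c_\infty(f):=\lim c(f^m)^{1/m}$.

\begin{thm}\label{local.thm}
Let $f,g:(\C^2,0)\to(\C^2,0)$ be dominant holomorphic germs that are conjugate
by a germ of a homeomorphism of $(\C^2,0)$. Then $c_\infty(f)=c_\infty(g)$.
\end{thm}

The next example shows that Theorem \ref{plane.thm} fails in dimension 3, and
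that primitivity cannot be dropped from Theorem \ref{space.thm}.

\begin{exmp}\label{skew.exmp}
Fix $d\geq 2$ and set $H(x,y):=(y,y^d-x)$. For $(w,z)\in\C^2\times\C$ let
$$
f(w,z):=\bigl(zH(w),z+1\bigr)\qtq{and} g(w,z):=(zw,z+1).
$$
Neither is an automorphism, $\lambda_1(f)=d$ and $\lambda_1(g)=1$. A continuous
family of automorphisms $\phi_z$ of $\C^2$ gives a conjugacy
$(w,z)\mapsto(\phi_z(w),z)$ between them as soon as
$$
\phi_{z+1}(zw)=zH\bigl(\phi_z(w)\bigr).
\eqno{(\ref{skew.exmp}.1)}
$$
Put $\phi_z:=H^{-1}$ and $\phi_{z+1}:=\mathrm{id}$ for $|\Re z|\leq\frac14$. For
$\frac14\leq\Re z\leq\frac34$ use a path of automorphisms joining $H^{-1}$ to
the identity. Equation (\ref{skew.exmp}.1) then defines $\phi_z$ everywhere
else, and no division by $z=0$ is needed.
\end{exmp}

Theorem \ref{plane.thm} also fails for general open surfaces.

\begin{exmp}
Let $E$ be an elliptic curve. The map $(x,y)\mapsto(x^2,y^2)$ of $(\C^*)^2$ and
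the map $(e,w)\mapsto(2e,2w)$ of $E\times\C$ are both conjugate to
multiplication by $2$ on $(\R/\Z)^2\times\R^2$. The first has $\lambda_1=2$ and
the second has $\lambda_1=4$.
\end{exmp}

Behind the global theorems is a statement that involves no dynamics.

\begin{defn}\label{halg.defn}
Let $h$ be a homeomorphism of $\C^n$. An irreducible hypersurface
$Z\subset\C^n$ is {\it $h$-algebraic} if $h(Z)$ is Zariski closed.

Let $F=\{Z_1,\dots,Z_r\}$ be a set of irreducible hypersurfaces with reduced
equations $p_1,\dots,p_r$. These give a morphism
$$
u=(p_1,\dots,p_r):U_F:=\C^n\setminus\textstyle{\bigcup_i}Z_i\to T_F:=(\C^*)^r.
$$
Let $B_F\subset T_F$ be the closure of its image and $G_F\subset T_F$ the
largest subtorus that preserves $B_F$. We say that $F$ is {\it full} if
$\dim B_F=n$, and {\it nondegenerate} if, in addition, $G_F$ is trivial.
\end{defn}

\begin{thm}\label{degree.thm}
Let $h$ be a homeomorphism of $\C^n$ and $F$ a finite set of $h$-algebraic
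hypersurfaces. Assume that
\begin{enumerate}
\item either $n=2$ and $F$ is full,
\item or $n=3$ and $F$ is nondegenerate.
\end{enumerate}
Then $\deg h(Z)\asymp\deg Z$ as $Z$ runs through all $h$-algebraic
hypersurfaces.
\end{thm}

For a single plane curve, the relation between the degree and the link at
infinity was studied in \cite{Neu89}. What we need is one constant that works
for infinitely many hypersurfaces.

\begin{say}[Outline of the proofs]
A conjugacy $h$ matches the critical loci of $f$ and $g$, and all their
preimages. This supplies many $h$-algebraic hypersurfaces. We fix finitely many
of them, with equations $p_i$, and measure the degree of any other one $Z$ by
the winding numbers of the $p_i$ along loops at infinity of $Z\cap U_F$.

If $Z$ is a curve, there is one such loop for each puncture; see Section
\ref{sec.winding}. If $Z$ is a surface, the loops that matter are the meridians
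of the boundary curves of a suitable compactification. In Section
\ref{sec.links} we recover them, up to sign, from the fundamental group of the
link at infinity. Here we use the dictionary between plumbing graphs and Seifert
pieces \cite{Neu81}, expressed through a dlt model as in \cite{KN15}.

Theorems \ref{plane.thm} and \ref{space.thm} are deduced in Section
\ref{sec.maps}, and Theorem \ref{local.thm} is proved in Section
\ref{sec.germs}. Section \ref{sec.open} lists the cases that we could not
settle.
\end{say}

\section{Winding numbers}\label{sec.winding}

\begin{say}[Components and normalizations]\label{norm.say}
We use the following standard fact. A homeomorphism $h:A\to A'$ between reduced
complex spaces of pure dimension $k$ maps irreducible components to irreducible
components, and it lifts to a homeomorphism of the normalizations.

To see this, set $A^\circ:=A\setminus\bigl(\sing A\cup h^{-1}(\sing A')\bigr)$.
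A closed set of topological dimension $\leq 2k-2$ does not disconnect a
connected $2k$-manifold. Hence, for every open $O\subset A$, the connected
components of $O\cap A^\circ$ correspond both to the irreducible components of
$O$ and to those of $h(O)$. These data, for all $O$, determine the normalization
as a topological space.
\end{say}

\begin{say}[Classes of units]\label{units.say}
A nowhere vanishing function $w$ on a space $U$ has a class $[w]\in H^1(U,\Z)$,
whose value on a loop is the winding number of $w$. In the notation of
(\ref{halg.defn}), the classes $[p_i]$ form a basis of $H^1(U_F,\Z)$.

Assume that the $Z_i$ are $h$-algebraic. By (\ref{norm.say}), $h(Z_i)$ is an
irreducible hypersurface; let $p'_i$ be its equation. Since $[p_i]$ generates
$H^1(\C^n\setminus Z_i,\Z)$,
$$
h^*[p'_i]=\pm[p_i].
\eqno{(\ref{units.say}.1)}
$$
Set $u_i:=p_i$ and $u'_i:=(p'_i)^{\pm1}$, choosing the signs so that
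$h^*[u'_i]=[u_i]$.
\end{say}

\begin{lem}\label{indep.lem}
With the notation of (\ref{units.say}), some monomials in the $u_i$ are
algebraically independent iff the same monomials in the $u'_i$ are. In
particular, if $F$ is full or nondegenerate, then so is
$h(F):=\{h(Z_1),\dots,h(Z_r)\}$.
\end{lem}

Proof. Units $w_1,\dots,w_k$ are algebraically independent iff the form
$d\log w_1\wedge\cdots\wedge d\log w_k$ is nonzero. Forms with logarithmic poles
at infinity inject into cohomology \cite[3.2.13]{Del71}, so this holds iff
$[w_1]\cup\cdots\cup[w_k]\neq0$ in rational cohomology. The latter condition is
preserved by $h$.

A full set $F$ is nondegenerate iff $U_F\to T_F/G$ has $n$-dimensional image for
every 1-dimensional subtorus $G$. Thus both properties in the last claim are
statements about the independence of monomials. \qed

\medskip

Next we compare the usual degrees with degrees computed using the $u_i$. A map
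between varieties of the same dimension has degree $0$ if it is not dominant.

\begin{lem}\label{big.lem}
Let $F$ be a full set of hypersurfaces in $\C^n$.
\begin{enumerate}
\item As $Z$ runs through all but finitely many irreducible hypersurfaces,
$$
\deg Z\asymp\sum_{i_1<\cdots<i_{n-1}}
\deg\bigl((u_{i_1},\dots,u_{i_{n-1}}):Z\cap U_F\to(\C^*)^{n-1}\bigr).
$$
\item As $\phi$ runs through all dominant rational self-maps of $\C^n$,
$$
\deg\phi\asymp\textstyle{\sum_i}\deg(u_i\circ\phi).
$$
\end{enumerate}
\end{lem}

Proof. Choose a smooth projective variety $X$ with a birational morphism to
$\PP^n$ such that $u$ extends to a morphism $X\to(\PP^1)^r$. Let $H$ and $L$ be
the pull-backs of $\mathcal O(1)$ and $\mathcal O(1,\dots,1)$. Both are nef and
big. So, for some $c>0$, there are effective $\Q$-divisors
$E_1\sim_{\Q}cL-H$ and $E_2\sim_{\Q}cH-L$.

If the birational transform $\tilde Z$ of $Z$ is not contained in
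$\supp(E_1+E_2)$, then $E_j\cdot H^aL^b\cdot\tilde Z\geq0$ whenever $a+b=n-2$.
Replacing $H$ by $L$ one factor at a time, we get
$H^{n-1}\cdot\tilde Z\asymp L^{n-1}\cdot\tilde Z$. The first number is $\deg Z$
and the second is $(n-1)!$ times the sum in (1).

For (2), restrict $\phi$ to a general line. We get a map $\PP^1\to X$ whose
image is not contained in $\supp(E_1+E_2)$. The degrees of $H$ and $L$ on it are
the two sides of (2). \qed

\begin{say}[Proof of Theorem \ref{degree.thm} for $n=2$]
Let $Z\notin F$ be $h$-algebraic and let $C$ be the normalization of
$Z\cap U_F$. If $\gamma_x$ is a small loop around the puncture $x$ of $C$, then
$$
\deg(u_i|_C)=\tfrac12\textstyle{\sum_x}\bigl|[u_i](\gamma_x)\bigr|.
$$
The punctures are the ends of $C$, and each $\gamma_x$ is determined by its end
up to sign. By (\ref{norm.say}) and (\ref{units.say}), the degree of $u_i$ on
$Z$ therefore equals the degree of $u'_i$ on $h(Z)$. Now apply
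(\ref{big.lem}.1) to $F$ and to $h(F)$, which is full by Lemma \ref{indep.lem}.
The finitely many exceptions only change the constant. \qed
\end{say}

\section{Links at infinity of affine surfaces}\label{sec.links}

In this section $S$ is a normal affine surface and
$u=(u_1,\dots,u_r):S\to(\C^*)^r$ is a morphism. We call $(S,u)$
{\it nondegenerate} if the closure of $u(S)$ is a surface that is not preserved
by any subtorus of positive dimension. The aim is to prove the following.

\begin{prop}\label{surface.prop}
Let $(S,u)$ and $(S',u')$ be nondegenerate, and let $h:S\to S'$ be a
homeomorphism such that $h^*[u'_i]=[u_i]$ for every $i$. Then, for all $i,j$,
$$
\deg\bigl((u'_i,u'_j):S'\to(\C^*)^2\bigr)\leq
2\pi\cdot\deg\bigl((u_i,u_j):S\to(\C^*)^2\bigr).
$$
\end{prop}

\begin{rem}
The two degrees can differ. Let $S=S'=(\C\setminus\{0,1\})^2$ and
$h(s,t)=(s,\bar t)$. Then $h$ matches the classes of
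$\bigl(st,(1-s)(1-t)\bigr)$, which has degree $2$, with those of
$\bigl(s/t,(1-s)/(1-t)\bigr)$, which has degree $1$.
\end{rem}

\begin{say}[A compactification]\label{model.say}
Let $(S,u)$ be nondegenerate. Choose a resolution of $S$ and compactify it to a
smooth projective surface $X$ with a simple normal crossing boundary $D$. Since
$S$ is affine, $D$ is connected and supports an effective, nef and big divisor
$A$. A closed subvariety of a torus with finite stabilizer is of log general
type \cite{Iit76}, so $K_X+D$ is big. In particular,
$$
(K_X+D)\cdot\Gamma>0\qtq{for every effective nef divisor}\Gamma\neq0.
\eqno{(\ref{model.say}.1)}
$$
If $(K_X+D)\cdot D_i<0$ for a component $D_i$ of $D$, then $D_i^2<0$ and we
contract it. Repeating this, we reach a dlt pair, again denoted by $(X,D)$, such
that $(K_X+D)\cdot D_i\geq0$ for every $i$. Property (\ref{model.say}.1) and the
existence of $A$ are preserved. See \cite[Sec.~3.3]{Kol13} for the local
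structure of the surface pairs that occur below.

Let $D_i^\circ$ be the complement of the nodes of $D$ in $D_i$. We view it as an
orbifold, with a cone point of order $m$ at each point where $X$ has a cyclic
quotient singularity of order $m$. By adjunction,
$(K_X+D)\cdot D_i=-\chi^{\rm orb}(D_i^\circ)$. Call $D_i$ {\it hyperbolic} if
this number is positive and {\it flat} if it is $0$. Applying
(\ref{model.say}.1) to $A$ shows that there is a hyperbolic component.

Since $D$ is connected, every flat $D_i$ contains a node. Hence $D_i^\circ$ is
either $\C^*$, or $\C$ with two cone points of order $2$. So the flat components
form chains. These are negative definite, since otherwise they would support an
effective nef divisor contradicting (\ref{model.say}.1). Contract them to get a
compact normal surface $\bar X$, whose boundary $\bar D=D_1+\cdots+D_k$ consists
of the hyperbolic components. Each contracted chain gives one of the following.
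\begin{enumerate}\setcounter{enumi}{1}
\item A toric germ, where $\bar D$ is the toric boundary.
\item The quotient of such a germ by an involution that interchanges the two
branches of the boundary and is free outside the origin.
\end{enumerate}
A {\it corner} is a point where $\bar D$ has two branches. Thus a corner is an
ordinary node or a point as in (\ref{model.say}.2).

At a corner $c$, the complement of $\bar D$ is locally homotopy equivalent to a
2-torus $\tau_c$. The meridians $a,b\in H_1(\tau_c,\Z)$ of the two branches are
linearly independent, and the local intersection number of the branches is
$$
q_c=\bigl[H_1(\tau_c,\Z):\Z a+\Z b\bigr]^{-1}.
$$
\end{say}

\begin{say}[The link]\label{link.say}
The end of $S$ is homeomorphic to $M\times[0,\infty)$, where $M$ is the boundary
of a regular neighborhood of $\bar D$. The 3-manifold $M$ has the following
pieces.

For each $D_i$ there is a Seifert manifold $M_i$, whose base is the hyperbolic
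orbifold $D_i^\circ$ with its punctures replaced by boundary circles. Its
general fiber is the meridian $\gamma_i$ of $D_i$. These pieces are glued along
the tori $\tau_c$. In addition, each point as in (\ref{model.say}.3) contributes
a twisted interval bundle over the Klein bottle, glued to a boundary torus of
some $M_i$.

All pieces are irreducible with incompressible boundary. The fibers on the two
sides of $\tau_c$ are $a$ and $b$, so they do not match. For a point as in
(\ref{model.say}.3), the two Seifert fibrations of the interval bundle have the
slopes $a\pm b$, and neither matches the fiber $a$ of $M_i$. Thus we have
described the JSJ decomposition of $M$.
\end{say}

The next lemma is the formula of \cite{ST08} for tropical multiplicities,
averaged over all directions.

\begin{lem}\label{angle.lem}
Let $w=(w_1,w_2):S\to(\C^*)^2$ be a morphism and set
$$
\nu_i:=\bigl([w_1](\gamma_i),[w_2](\gamma_i)\bigr)
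=\bigl(\ord_{D_i}w_1,\ord_{D_i}w_2\bigr)\in\R^2.
$$
Fix any Euclidean metric on $\R^2$ that has the standard area form. For a corner
$c$ whose branches lie on $D_{i(c)}$ and $D_{j(c)}$, let $\theta_c\in[0,\pi]$ be
the angle between $\nu_{i(c)}$ and $\nu_{j(c)}$. Then
$$
2\pi\cdot\deg w=
\textstyle{\sum_c}\ q_c\,|\nu_{i(c)}|\,|\nu_{j(c)}|\,\theta_c\sin\theta_c.
$$
\end{lem}

Proof. Let $v\in\R^2$ be a unit vector that is not a multiple of any $\nu_i$. We
count the preimages of a general point $y\in(\C^*)^2$ with
$(-\log|y_1|,-\log|y_2|)=Rv$ and $R\gg1$. They are all close to $\bar D$.

Near a point of $D_i$ that is not a corner, $(-\log|w_1|,-\log|w_2|)$ stays at a
bounded distance from $\R\nu_i$, so there are no preimages. The same applies to
a corner where $\nu_{i(c)},\nu_{j(c)}$ are dependent. At any other corner, $w$
is monomial in suitable toric coordinates. The induced map
$H_1(\tau_c,\Z)\to\Z^2$ has index $q_c|\det(\nu_{i(c)},\nu_{j(c)})|$. This is
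the number of preimages near $c$ if $v$ lies in the cone spanned by $\nu_{i(c)}$
and $\nu_{j(c)}$, and there are none otherwise. Integrating over $v$ gives the
formula. \qed

\begin{say}[Proof of Proposition \ref{surface.prop}]\label{surface.pf}
Write $w,w'$ for the two maps to $(\C^*)^2$ that we compare, and mark all objects
attached to $S'$ with a prime.

Some pair of the $u_i$ has positive degree, so $\bar D$ has a corner by Lemma
\ref{angle.lem}. Thus $M$ is Haken, and so is $M'$. Since $h$ is proper, it
induces an isomorphism $\pi_1(M)\cong\pi_1(M')$ between the fundamental groups
of the ends, which matches the classes $[u_i]$ and $[u'_i]$. By \cite{Wal68},
this isomorphism comes from a homeomorphism $\eta:M\to M'$.

The JSJ decomposition is unique up to isotopy, and so is the Seifert fibration of
a piece with hyperbolic base \cite[Chaps.~VI, IX]{Jac80}. After an isotopy and a
renumbering, $\eta$ therefore maps $M_i$ to $M'_i$, $\tau_c$ to $\tau'_c$ and
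$\gamma_i$ to $\epsilon_i\gamma'_i$, for some $\epsilon_i=\pm1$. Hence
$$
\nu'_i=\epsilon_i\nu_i\qtq{and}q'_c=q_c.
\eqno{(\ref{surface.pf}.1)}
$$
Orient $\tau_c$ as the boundary of the side whose fiber is $a$. Then the sign of
the intersection number $a\cdot b$ is the same for every corner and for both
choices of the side, because every corner is a finite quotient of
$(xy=0)\subset\C^2$. It follows that
$$
\epsilon_{i(c)}\epsilon_{j(c)}=\deg\eta\qtq{for every corner}c.
\eqno{(\ref{surface.pf}.2)}
$$

\medskip
{\bf Case 1.} If $\deg\eta=1$, then $\theta'_c=\theta_c$ for every $c$ that
contributes to the sum in Lemma \ref{angle.lem}. So $\deg w'=\deg w$.

\medskip
{\bf Case 2.} Assume that $\deg\eta=-1$. The signs $\epsilon_i$ divide
$\{1,\dots,k\}$ into two classes $I$ and $J$, and every corner joins a curve in
$I$ to a curve in $J$. Let $Q=(D_i\cdot D_j)$ be the intersection matrix on
$\bar X$. By (\ref{surface.pf}.1), $Q'_{ij}=Q_{ij}$ for $i\neq j$.

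To find the diagonal entries, let $V_i$ be a regular neighborhood of $D_i$. It
is a rational homology manifold with $H_2(V_i,\Q)=\Q[D_i]$. The complement
$V_i\setminus\bar D$ is homotopy equivalent to the union of $M_i$ and the
interval bundles glued to it. For each corner $c\in D_i$, let $b_c$ be the
meridian of the other branch. The homology sequence of the pair
$(V_i,V_i\setminus\bar D)$ shows that, up to a scalar,
$$
Q_{ii}\gamma_i+\textstyle{\sum_{c\in D_i}}q_cb_c=0
$$
is the only relation between these meridians in $H_1(V_i\setminus\bar D,\Q)$.
The sum is not empty, since $\bar D$ is connected. As $\eta$ sends $\gamma_i$ to
$\epsilon_i\gamma'_i$ and $b_c$ to $-\epsilon_ib'_c$, we get $Q'_{ii}=-Q_{ii}$.
Thus
$$
Q'=-\epsilon Q\epsilon\qtq{where}
\epsilon=\operatorname{diag}(\epsilon_1,\dots,\epsilon_k).
$$
By the Hodge index theorem and the existence of $A$, both $Q$ and $Q'$ have
exactly one positive eigenvalue. Therefore $Q$ has rank $2$.

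The image $u(S)$ is not contained in a translate of a 2-dimensional subtorus. So
the divisors of the $u_i$ span a subspace of $\ker Q$ of dimension $\geq3$, and
$k\geq5$. We may assume that $|I|\geq3$. The curves $\{D_i:i\in I\}$ give
nonzero, pairwise orthogonal vectors in the nondegenerate plane $\R^k/\ker Q$.
Three such vectors exist only if they lie on one isotropic line. Hence $Q$
vanishes on $I\times I$, and there are $x_i,y_j>0$ such that $Q_{ij}=x_iy_j$ for
$i\in I$, $j\in J$. Since the divisors of $w_1,w_2$ lie in $\ker Q$,
$$
\textstyle{\sum_{j\in J}}\,y_j\nu_j=0.
\eqno{(\ref{surface.pf}.3)}
$$
Let $\theta_{ij}$ be the angle between $\nu_i$ and $\nu_j$. Lemma
\ref{angle.lem} now reads
$$
\begin{array}{lcl}
2\pi\cdot\deg w&=&\sum_{i\in I,\,j\in J}\ x_i|\nu_i|\cdot y_j|\nu_j|\cdot
\theta_{ij}\sin\theta_{ij},\\[1ex]
2\pi\cdot\deg w'&=&\sum_{i\in I,\,j\in J}\ x_i|\nu_i|\cdot y_j|\nu_j|\cdot
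(\pi-\theta_{ij})\sin\theta_{ij}.
\end{array}
\eqno{(\ref{surface.pf}.4)}
$$
If the vectors $\{\nu_j:j\in J\}$ lie on a line, then, by (\ref{surface.pf}.3),
the weights $y_j|\nu_j|$ have the same sum on its two halves. The two sums in
(\ref{surface.pf}.4) are then equal.

Otherwise $Y:=\sum_{j\in J}y_j|\nu_j|$ is a proper function on the space of
Euclidean metrics with the standard area form. Use a metric that minimizes it.
The vanishing of the first variation says that
$\sum_{j\in J}y_j|\nu_j|\cos(2\theta_{ij})=0$ for every $i$, that is,
$$
\textstyle{\sum_{j\in J}}\,y_j|\nu_j|\sin^2\theta_{ij}=\tfrac12Y.
$$
On $[0,\pi]$ we have $\theta\sin\theta\geq\sin^2\theta$ and
$(\pi-\theta)\sin\theta\leq\pi$. So the first sum in (\ref{surface.pf}.4) is at
least $\frac12Y\sum_ix_i|\nu_i|$ and the second is at most
$\pi Y\sum_ix_i|\nu_i|$. This gives $\deg w'\leq2\pi\cdot\deg w$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{degree.thm} for $n=3$]
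Let $\Sigma\subset B_F$ be the union of all translates of positive dimensional
subtori that are contained in $B_F$. It is a proper closed subset \cite{BZ95};
we recall why. Fix equations for $B_F$ and suppose that $xG\subset B_F$. Take
all ratios of monomials in these equations that are trivial on $G$, and let
$G^+\supset G$ be the identity component of their common kernel. Then
$xG^+\subset B_F$. There are only finitely many possibilities for $G^+$, and for
each of them $\{x:xG^+\subset B_F\}$ is closed. It is not all of $B_F$, since
$G_F$ is trivial.

The map $u:U_F\to B_F$ is generically finite. So, with finitely many exceptions,
an irreducible hypersurface $Z$ maps to a surface that is not contained in
$\Sigma$. If $S$ is the normalization of $Z\cap U_F$, then $(S,u)$ is
nondegenerate. By Lemma \ref{indep.lem}, the same reasoning applies to $h(F)$.

Therefore, by (\ref{norm.say}) and (\ref{units.say}), Proposition
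\ref{surface.prop} applies, in both directions, to $Z$ and $h(Z)$ for all but
finitely many $h$-algebraic $Z$. We conclude by (\ref{big.lem}.1). \qed
\end{say}

\section{Rational maps}\label{sec.maps}

In this section $f,g:\C^n\dashrightarrow\C^n$ are dominant rational maps and $h$
is a homeomorphism such that $h\circ f=g\circ h$. Then $h$ also conjugates $f^m$
to $g^m$. Let $\cZ$ be the set of all $h$-algebraic hypersurfaces. If $p$ is the
equation of $Z\in\cZ$, then $p'$ denotes the equation of $h(Z)$.

\begin{lem}\label{supply.lem}
The set $\cZ$ has the following properties.
\begin{enumerate}
\item If $f$ is not a polynomial automorphism, then $\cZ\neq\emptyset$.
\item Let $(p=0)\in\cZ$ and $m\geq1$. Then there are distinct $(q_j=0)\in\cZ$
and integers $e_j$ such that, up to constant factors,
$$
p\circ f^m=\textstyle{\prod_j}q_j^{e_j}\qtq{and}
p'\circ g^m=\textstyle{\prod_j}(q'_j)^{\pm e_j}.
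$$
\end{enumerate}
\end{lem}

Proof. Let $P_f$ be the union of the polar sets of the coordinate functions of
$f$. A point lies outside $P_f$ iff $f$ is bounded on a dense open subset of some
neighborhood of it. Thus $h(P_f)=P_g$, which proves (1) if $f$ is not polynomial.

If $f$ is polynomial, then so is $g$. The zero set of the Jacobian of $f$ is the
set of points where $f$ is not locally injective, so $h$ maps it to that of $g$.
If it is empty and $f$ is not an automorphism, then $f$ is not proper, since
$\C^n$ is simply connected. In this case the set of points over which $f$ is not
proper is a nonempty hypersurface \cite{Jel93}, and $h$ maps it to the
corresponding set for $g$. This proves (1).

For (2) we may assume that $m=1$. The set $P_f\cup f^{-1}(p=0)$ is empty or a
hypersurface, and $h$ maps it to $P_g\cup g^{-1}(p'=0)$. By (\ref{norm.say}), its
components $(q_j=0)$ belong to $\cZ$. On its complement, $p\circ f$ is a unit and
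$$
h^*[p'\circ g]=f^*h^*[p']=\pm[p\circ f].
$$
Expand both sides in the basis $[q_j]$ and use (\ref{units.say}.1). \qed

\begin{lem}\label{growth.lem}
Assume that $\cZ$ contains a full set and that $\deg h(Z)\asymp\deg Z$ for
$Z\in\cZ$. Then $\deg f^m\asymp\deg g^m$.
\end{lem}

Proof. The degree of $\prod_jq_j^{e_j}$ lies between
$\frac12\sum_j|e_j|\deg q_j$ and $\sum_j|e_j|\deg q_j$. So (\ref{supply.lem}.2)
gives $\deg(p\circ f^m)\asymp\deg(p'\circ g^m)$ for every $(p=0)\in\cZ$. Let
$F\subset\cZ$ be full. Then $h(F)$ is full by Lemma \ref{indep.lem}, and we apply
(\ref{big.lem}.2) to both. \qed

\medskip

Let $K\subset\C(x_1,\dots,x_n)$ be the field generated over $\C$ by the equations
of the members of $\cZ$. By Lemma \ref{supply.lem}, $f^*K\subset K$, and
$K\neq\C$ unless $f$ is a polynomial automorphism.

\begin{say}[Proof of Theorem \ref{space.thm}]
Since $f$ is primitive, $K$ has transcendence degree $n$, so $\cZ$ contains a
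full set. By Lemma \ref{growth.lem}, it remains to show that
$\deg h(Z)\asymp\deg Z$ on $\cZ$. This is clear if $\cZ$ is finite, and it
follows from Theorem \ref{degree.thm} if $n=2$. So let $n=3$ and let $\cZ$ be
infinite. We need to find a nondegenerate subset.

Among the full sets $F\subset\cZ$ with at least $4$ elements, choose one for
which $s:=\dim G_F$ is minimal. No nontrivial monomial in the $p_i$ is constant,
so $B_F$ is not a translate of a subtorus. Thus $s<3$. Let $L_F$ be the algebraic
closure in $\C(x_1,x_2,x_3)$ of the field generated by those monomials in the
$p_i$ that, as characters of $T_F$, are trivial on $G_F$. Its transcendence
degree is $\dim(B_F/G_F)=3-s$.

By Lemma \ref{supply.lem}, there is a finite set $F\subset E\subset\cZ$ that
contains the zeros and poles of all the $p_i\circ f$. We have two homomorphisms
$T_E\to T_F$. One is the projection, and the other expresses the $p_i\circ f$ as
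monomials. Each maps $B_E$ dominantly to a translate of $B_F$, and hence maps
$G_E$ into $G_F$. This shows that
$$
L_F\subset L_E\qtq{and}f^*L_F\subset L_E.
$$
By the minimality of $s$, the transcendence degree of $L_E$ is at most $3-s$. So
$L_E=L_F$ and $f^*L_F\subset L_F$. Primitivity now forces $s=0$. Thus $F$ is
nondegenerate and Theorem \ref{degree.thm} applies. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{plane.thm}]
If $f$ is a polynomial automorphism, then $g$ is polynomial and bijective, so it
is an automorphism too. In this case $\log\lambda_1$ is the topological entropy
of the extension to the one-point compactification of $\C^2$
\cite{FM89, Smi90}, and we are done.

Otherwise $K\neq\C$. If $K$ has transcendence degree $2$, we use Theorem
\ref{degree.thm} and Lemma \ref{growth.lem}.

Finally assume that $K$ has transcendence degree $1$, and fix $(p=0)\in\cZ$. Any
two algebraically dependent polynomials are polynomials in a third one
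\cite[Sec.~1.2]{Sch00}. If both are irreducible, they are linear in it. Hence
every member of $\cZ$ is a level set of $p$. By (\ref{supply.lem}.2),
$p\circ f=\rho(p)$ for a nonconstant $\rho\in\C(t)$. By Lemma \ref{indep.lem},
the same argument gives $p'\circ g=\rho'(p')$.

For $p\circ f^m=\rho^m(p)$, the number $\sum_j|e_j|$ in (\ref{supply.lem}.2)
counts the zeros and poles of the iterate $\rho^m$ in $\C$, with multiplicities.
So it lies between $(\deg\rho)^m$ and $2(\deg\rho)^m$. It is the same number for
$g$, hence $\deg\rho=\deg\rho'$. We also have $\lambda_2(f)=\lambda_2(g)$, since
this is the number of preimages of a general point. The product formula of
\cite{DN11}, applied to the fibrations $p$ and $p'$, gives
$$
\lambda_1(f)=\max\Bigl\{\deg\rho,\frac{\lambda_2(f)}{\deg\rho}\Bigr\}
=\max\Bigl\{\deg\rho',\frac{\lambda_2(g)}{\deg\rho'}\Bigr\}=\lambda_1(g).
$$
This completes the proof. \qed
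\end{say}

\section{Holomorphic germs}\label{sec.germs}

In the local setting, the role of Theorem \ref{degree.thm} is played by the
topological invariance of the multiplicity of a plane branch \cite{Zar32}.

\begin{say}[Proof of Theorem \ref{local.thm}]\label{local.pf}
Let $h$ be the conjugacy and $\m\subset\mathcal O_{\C^2,0}$ the maximal ideal.
If $f$ is invertible, then so is $g$, and both rates are $1$. So assume that $f$
is not invertible.

Let $\cZ$ be the set of branches $C=(p=0)$ such that $h(C)$ is an analytic branch
$(p'=0)$. It contains the branches of the critical locus, so it is not empty.
The proof of (\ref{supply.lem}.2) works for germs, and $\ord q=\ord q'$ for
$(q=0)\in\cZ$ by \cite{Zar32}. Hence
$$
\ord(p\circ f^m)=\ord(p'\circ g^m)\qtq{for}(p=0)\in\cZ.
\eqno{(\ref{local.pf}.1)}
$$

If $\cZ$ contains two branches $(p=0)$ and $(q=0)$, then
$\m^N\subset(p,q)\subset\m$ for some $N$. Thus
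$$
c(f^m)\leq\min\bigl\{\ord(p\circ f^m),\ord(q\circ f^m)\bigr\}\leq N\cdot c(f^m).
$$
The same holds for $g$, so $c(f^m)\asymp c(g^m)$ by (\ref{local.pf}.1).

Otherwise $\cZ$ consists of a single branch $C=(p=0)$. Then $p\circ f$ is a unit
times $p^k$ for some $k\geq1$, and $f(C)\subset C$. Let $e$ be the local degree
of $f$ on the normalization of $C$, and set $e=\infty$ if $f(C)=\{0\}$. Both $k$
and $e$ are the same for $g$. So it is enough to prove that
$$
c_\infty(f)=\min\{k,e\}.
$$
We have $c(f^m)\leq\ord(p\circ f^m)=k^m\ord p$, and restricting to a
parametrization of $C$ gives $c(f^m)\leq e^m$. This proves one inequality, and
settles the case $e=1$.

Assume that $e\geq2$. Choose $N$ such that every function on the normalization of
$C$ that vanishes to order $N$ lies in $\m\mathcal O_C$. Fix $r$ with
$l:=\lfloor e^r/N\rfloor\geq1$; if $e=\infty$, take $l:=k^r$. Then
$(f^r)^*\m\subset\m^l+(p)$, and so
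$$
c(f^{m+r})\geq\min\bigl\{l\cdot c(f^m),k^m\bigr\}.
$$
By induction, $c\bigl(f^{(j+1)r}\bigr)\geq\min\{l,k^r\}^j$. Hence
$c_\infty(f)^r\geq\min\{l,k^r\}$, and letting $r\to\infty$ gives the other
inequality. \qed
\end{say}

\section{Open problems}\label{sec.open}

\subsection*{Higher dimensions}{\ }

\begin{ques}
Does Theorem \ref{space.thm} hold for $n\geq4$?
\end{ques}

Every step of the proof works in all dimensions, except for Proposition
\ref{surface.prop}. For a smooth affine variety of dimension $\geq3$, the
fundamental group at infinity is the fundamental group of the variety. It is
often abelian, and then it does not single out any meridians. Locally there is a
further obstacle, since the multiplicity of a hypersurface germ in $\C^4$ is not
a topological invariant \cite{OAI26}.

\subsection*{The remaining cases in dimension three}{\ }

\begin{ques}
Is $\lambda_2$ a topological invariant of primitive maps of $\C^3$ that are not
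birational?
\end{ques}

\begin{ques}
Is $\lambda_1$ a topological invariant of primitive polynomial automorphisms of
$\C^3$?
\end{ques}

For an automorphism the set $\cZ$ may be empty, so winding numbers give no
information.

\end{document}
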